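\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\newcommand\fa{\mathfrak a}

\begin{document}
\title{Quadratic Summands and the Triply Exponential Regularity of Ideals Generated by $n$ Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\def\thefootnote{}
\footnote{Mathematics Subject Classification 2020: 13D02, 13P10.\\
Keywords: Castelnuovo--Mumford regularity; Stillman's question; quadrics; syzygies.}

\begin{abstract}
We prove that the largest Castelnuovo--Mumford regularity of an ideal generated by $n$ quadrics, in any number of variables and over any field, is $2^{2^{2^{\Theta(n)}}}$. The lower bound coming from Koh's examples is doubly exponential. Our tool is a splitting theorem: the cokernel of any $m\times m$ matrix of linear forms is a direct summand of an algebra defined by $O(\log m)$ equations of degree at most two. The triply exponential degrees occur already among the first syzygies, and hence in every Gr\"obner basis.
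\end{abstract}

\section{Introduction}

Let $S$ be a standard graded polynomial ring over a field $K$. For a finitely generated graded $S$-module $M$ we put
$$t_i(M)=\sup\{j : \Tor_i^S(M,K)_j\neq 0\},\qquad \reg M=\max_i\,(t_i(M)-i).$$
An ideal generated in degrees at most $d$ in $N\geq 2$ variables has regularity at most $(2d)^{2^{N-2}}$. This is due to Galligo and Giusti in characteristic zero and to Caviglia and Sbarra \cite{CS} in general. By the work of Mayr and Meyer \cite{MM} and of Bayer and Stillman \cite{BS}, the doubly exponential dependence on $N$ cannot be avoided.

Stillman asked whether the projective dimension and the regularity of an ideal are bounded in terms of the number and the degrees of its generators, independently of $N$ (see \cite{PS}). Ananyan and Hochster proved that they are, first for quadrics \cite{AH1} and then in general \cite{AH2}. Explicit bounds are given in \cite{AH3} and \cite{CLM}, and they leave open the true rate of growth.

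Our purpose is to determine this rate for the regularity of ideals of quadrics. Let
$$R_K(n)=\sup\ \reg S/I,$$
where $S$ runs over all polynomial rings over $K$ and $I$ over the ideals generated by at most $n$ quadratic forms. The results of \cite{AH3} and \cite{CS} give a triply exponential upper bound for $R_K(n)$. To our knowledge, the published lower bounds are doubly exponential. They come from the following quadratic version of the Mayr--Meyer construction (see \cite{Ko}, and also \cite{MP}).

\begin{theorem}[Koh]\label{koh}
For every $r\geq 1$ there are a polynomial ring $P_r$ over $K$ in at most $22r$ variables and an ideal $I_r\subset P_r$, generated by at most $22r$ forms of degree $1$ or $2$, such that $t_2(P_r/I_r)\geq 2^{2^{r-1}}$.
\end{theorem}

There was a reason to expect two exponentials to be the right number. As Caviglia observed (see \cite{MS}), one can divide by a regular sequence of linear forms until the number of variables equals the projective dimension. So the quadratic bound on the projective dimension proposed in \cite[Question 6.2]{HMMS} and \cite[Conjecture 11.4]{AH3} would give $R_K(n)\leq 2^{2^{O(n^2)}}$. For recent work on that bound see \cite{GMM}.

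We show that this expectation fails and that all three exponentials are needed.

\begin{theorem}\label{main}
There is an absolute constant $\gamma$ such that, for every field $K$ and all large $n$,
$$\frac n4-\gamma(\log n)^2\ \leq\ \log\log\log R_K(n)\ \leq\ n+\log n+1 .$$
The lower bound remains true if $\reg S/I$ is replaced by $t_2(S/I)$ in the definition of $R_K(n)$.
\end{theorem}

The lower bound follows from Theorem \ref{koh} and from a general statement: if we may add variables, the number of quadrics can be replaced by a multiple of its logarithm, with almost no loss in the degrees of the syzygies.

\begin{theorem}\label{compress}
There is an absolute constant $\gamma_0$ with the following property. Let $m\geq 4$, let $P$ be a polynomial ring in at most $m$ variables, and let $I\subset P$ be generated by at most $m$ forms of degree $1$ or $2$. Then there are a polynomial ring $S$ and an ideal $J\subset S$, generated by at most
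$$4\log m+\gamma_0(\log\log m)^2$$
quadrics, such that $t_i(S/J)\geq t_i(P/I)-1$ for every $i$.
\end{theorem}

The construction uses a device of McCullough \cite{Mc}, developed further in \cite{B}: over an Artinian monomial complete intersection, a single equation imposes many separate conditions on the socle, one for each complementary monomial. In those papers an exponential number of conditions requires equations of growing degree. Here we replace the monomials by new variables placed on a binary tree, and two quadrics control each level of the tree. We also use the standard way of lowering degrees by giving names to partial products.

In Section 2 we define quadratic summands and relate them to syzygies. In Section 3 we prove the splitting theorem. Section 4 contains the proofs of Theorems \ref{main} and \ref{compress} and two corollaries.

The field $K$ is arbitrary. All polynomial rings have finitely many variables, and all logarithms are to base $2$.

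\section{Quadratic summands: definition and properties}

The letters $u,x,y,z$ denote finite sets of variables. The \emph{$z$-degree} is the grading in which the variables of $z$ have degree $1$ and all other variables have degree $0$. The word \emph{degree} alone means total degree.

\begin{definition}
A $K[z]$-module $C$ is an \emph{$r$-quadratic summand} if there are variables $x$ and polynomials $f_1,\dots,f_r\in K[x,z]$ of degree at most $2$ such that $C$ is a direct summand of
$$K[x,z]/(f_1,\dots,f_r)$$
as a $K[z]$-module.

A graded $K[z]$-module $C$ is a \emph{graded $r$-quadratic summand} if moreover the $f_i$ can be chosen homogeneous for the $z$-degree, and the inclusion and the projection can be chosen to preserve the $z$-degree.
\end{definition}

The $f_i$ need not be homogeneous for the total degree. The projection onto $C$ need not be linear over $K[x]$.

\begin{remark}\label{linear}
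Let $U=K[u_1,\dots,u_N]$ and let $\fa\subset U$ be generated by $s$ polynomials of degree at most $2$. Then $U/\fa$ is the cokernel of an $(N+1)\times(N+s)$ matrix with entries of degree at most $1$.

Indeed, write each generator of $\fa$ as $\ell_0+\sum_i u_i\ell_i$ with $\deg\ell_i\leq 1$. Take module generators $e_0,\dots,e_N$, the $N$ relations $e_i-u_ie_0$, and one relation $\sum_{i=0}^N\ell_ie_i$ for each generator of $\fa$.
\end{remark}

The next lemma allows us to replace a part of a system of equations by a shorter one.

\begin{lemma}\label{subst}
Let $U=K[u]$ and let $T=U/\fa$ be an $r$-quadratic summand over $U$. Let $g_1,\dots,g_s\in U[y,z]$ have degree at most $2$ and be homogeneous for the $z$-degree. Then every graded direct summand of the $K[z]$-module $T[y,z]/(g_1,\dots,g_s)$ is a graded $(r+s)$-quadratic summand.
\end{lemma}

\begin{proof}
By hypothesis $T$ is a direct summand of a $U$-module $T'=U[x]/(f_1,\dots,f_r)$ with $\deg f_i\leq 2$. Put $B=U[y,z]/(g_1,\dots,g_s)$. Then $T\otimes_UB=T[y,z]/(g_1,\dots,g_s)$ is a direct summand of the $B$-module
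$$T'\otimes_UB=K[u,x,y,z]/(f_1,\dots,f_r,g_1,\dots,g_s).$$
Since $T$ and $T'$ lie in $z$-degree $0$, the inclusion and the projection preserve the $z$-degree.
\end{proof}

We now return to homogeneous ideals.

\begin{lemma}\label{dehom}
Let $h$ be a single variable and let $S=K[h,x,z]$ be bigraded by degree and $z$-degree. Let $M$ be a finitely generated bigraded $S$-module, generated by elements of degree $0$ and $z$-degree at most $\varepsilon$. Give $\overline M=M/(h-1)M$ the $z$-degree. If $\Tor_i^{K[z]}(\overline M,K)_j\neq 0$, then $t_i(M)\geq j-\varepsilon$.
\end{lemma}

\begin{proof}
Let $G_\bullet$ be the minimal bigraded free resolution of $M$. Every nonzero bihomogeneous element $e$ of $G_0$ satisfies
\begin{equation}\label{ineq}
\deg e\geq \deg_z e-\varepsilon .
\end{equation}
This property passes to bigraded submodules and to their minimal free covers. So it holds in every $G_i$.

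Since $M$ is graded, $h-1$ is a nonzerodivisor on $M$. Hence $\overline G_\bullet=G_\bullet/(h-1)G_\bullet$ is a resolution of $\overline M$. Its terms are free over $K[x,z]$, and so over $K[z]$. Therefore $\Tor_i^{K[z]}(\overline M,K)$ is a graded subquotient of $\overline G_i/(z)\overline G_i$. This last module is nonzero only in the $z$-degrees of the basis elements of $G_i$. So $G_i$ has a basis element of $z$-degree $j$, and by \eqref{ineq} its degree is at least $j-\varepsilon$.
\end{proof}

\begin{proposition}\label{transfer}
Let $C$ be a finitely generated graded $r$-quadratic summand over $K[z]$. Then there are a polynomial ring $S$ and an ideal $J\subset S$, generated by at most $r$ quadrics, such that $t_i(S/J)\geq t_i(C)$ for every $i$.
\end{proposition}

\begin{proof}
Let $f_1,\dots,f_r\in K[x,z]$ be as in the definition. Put $S=K[h,x,z]$ and let $J$ be generated by the quadratic forms $h^2f_\nu(x/h,z/h)$, $1\leq\nu\leq r$. They are homogeneous for the $z$-degree too. For $M=S/J$ we have $\overline M=K[x,z]/(f_1,\dots,f_r)$. Thus $\Tor_i^{K[z]}(C,K)$ is a graded direct summand of $\Tor_i^{K[z]}(\overline M,K)$, and we apply Lemma \ref{dehom} with $\varepsilon=0$.
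\end{proof}

\section{A splitting theorem for cokernels of linear matrices}

Fix $p\geq 1$ and put $k=2p$. A \emph{word} is a finite sequence $w=w_1\cdots w_j$ of elements of $\{0,1\}$. We write $|w|=j$ for its length, $vw$ for the concatenation of two words, and $\bar w$ for the word obtained by exchanging $0$ and $1$.

Take variables $a_{j,i,\alpha}$ for $1\leq i\leq j\leq k$ and $\alpha\in\{0,1\}$, and let
$$T=K[a]/(a_{j,i,\alpha}^2\ \text{for all } j,i,\alpha).$$
For a word $w$ of length $j\leq k$ we put
$$\mu_w=\prod_{i=1}^ja_{j,i,w_i},\qquad \sigma_j=\prod_{i=1}^ja_{j,i,0}\,a_{j,i,1}.$$
In particular $\mu_\emptyset=\sigma_0=1$. If $|v|=|w|=j$, then in $T$
\begin{equation}\label{dual}
\mu_v\mu_{\bar w}=\begin{cases}\sigma_j&\text{if } v=w,\\ 0&\text{if } v\neq w.\end{cases}
\end{equation}

We need a second presentation of $T$. For $1\leq i\leq j\leq k-1$ take further variables $b_{j,i}$ and $c_{j,i}$, and set $c_{j,0}=1$ for $0\leq j\leq k-1$. Let $U=K[a,b,c]$, and let $\fa\subset U$ be generated by the polynomials
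$$a_{j,i,\alpha}^2,\qquad b_{j,i}-a_{j,i,0}\,a_{j+1,i,0}-a_{j,i,1}\,a_{j+1,i,1},\qquad c_{j,i}-c_{j,i-1}b_{j,i}.$$
The last two families only define $b$ and $c$ in terms of $a$, so $U/\fa=T$. The number of variables of $U$ and the number of these generators are both $k(k+1)+k(k-1)=2k^2$. Expanding the product $c_{j,j}=b_{j,1}\cdots b_{j,j}$, we obtain in $T$
\begin{equation}\label{sum}
a_{j+1,j+1,\alpha}\,c_{j,j}=\sum_{|v|=j}\mu_v\,\mu_{v\alpha}\qquad(0\leq j\leq k-1).
\end{equation}

Now take a variable $y_w$ for each word with $1\leq|w|\leq k$, and set $y_\emptyset=1$. Consider the $2k$ polynomials of degree at most $2$
$$q_{j,\alpha}=\sum_{|v|=j}y_v\,y_{v\alpha}-a_{j+1,j+1,\alpha}\,c_{j,j}\ \in U[y]\qquad(0\leq j\leq k-1,\ \alpha\in\{0,1\}),$$
and let $Q=T[y]/(q_{j,\alpha}\ \text{for all } j,\alpha)$. By \eqref{sum} there is a homomorphism of $T$-algebras
$$\pi:Q\to T,\qquad \pi(y_w)=\mu_w .$$
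The main point is that $y_w$ acts like $\mu_w$ already in $Q$, provided we apply it to suitable elements of $T$.

\begin{lemma}\label{tree}
Let $0\leq j\leq k$ and let $N_j\subset T$ be the ideal generated by $\prod_{i<j}\sigma_i$. For every word $w$ of length $j$ and every $e\in N_j$ we have $y_we=\mu_we$ in $Q$.
\end{lemma}

\begin{proof}
For $j=0$ both $y_\emptyset$ and $\mu_\emptyset$ are $1$. Assume the statement for some $j<k$. Let $|w|=j$, $\alpha\in\{0,1\}$ and $e\in N_{j+1}$. Write $e=\sigma_je'$ with $e'\in N_j$, and put $f=\mu_{\bar w}e'\in N_j$. By the induction hypothesis and \eqref{dual}, for $|v|=j$ we have
$$y_vf=\mu_vf=\begin{cases}e&\text{if } v=w,\\ 0&\text{if } v\neq w.\end{cases}$$
Using \eqref{sum}, we get in $Q$
$$0=q_{j,\alpha}f=\sum_{|v|=j}(y_vf)\,y_{v\alpha}-\sum_{|v|=j}(\mu_vf)\,\mu_{v\alpha}=e\,y_{w\alpha}-e\,\mu_{w\alpha}.$$
This is the statement for the word $w\alpha$.
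\end{proof}

Let $L$ be a $2^p\times2^p$ matrix over $K[z]$ with entries of degree at most $1$. We index its rows and columns by the words of length $p$, and write $\ell_{v,w}$ for the entry in column $v$ and row $w$. So $\coker L$ has generators $e_w$ and, for each $v$, the relation $\sum_w\ell_{v,w}e_w$. The whole matrix is recorded in one polynomial of degree at most $2$:
$$F=\sum_{|v|=|w|=p}\ell_{v,w}\,y_{vw}.$$

\begin{proposition}\label{split}
The $K[z]$-module $\coker L$ is a direct summand of $Q[z]/(F)$. If the entries of $L$ are linear forms and the $e_w$ have degree $0$, it is a graded direct summand for the $z$-degree.
\end{proposition}

\begin{proof}
For words $v,w$ of length $p$ we put
$$A_v=\prod_{i=1}^pa_{k,i,v_i},\qquad B_w=\prod_{i=1}^pa_{k,p+i,w_i},$$
so that $\mu_{vw}=A_vB_w$. Let $\sigma=\sigma_1\cdots\sigma_{k-1}$ and $\tau=\prod_{i=1}^pa_{k,i,0}\,a_{k,i,1}$. As in \eqref{dual}, the product $A_{v'}A_{\bar v}$ is $\tau$ if $v'=v$ and is zero otherwise. Consider the monomials
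$$D_v=\sigma A_{\bar v},\qquad E_w=\sigma\tau B_w ,$$
and let $\overline F=\sum\ell_{v,w}A_vB_w\in T[z]$ be the image of $F$ under $\pi$. In $T[z]$ we have
\begin{equation}\label{column}
\overline F\,D_v=\sum_w\ell_{v,w}E_w .
\end{equation}
Since $D_v\in N_k$, Lemma \ref{tree} gives $FD_v=\overline FD_v$ in $Q[z]$. So the right-hand side of \eqref{column} vanishes in $Q[z]/(F)$, and we have a $K[z]$-linear map
$$\iota:\coker L\to Q[z]/(F),\qquad \iota(e_w)=E_w .$$

We construct a left inverse. Grade $T[z]$ by the free abelian group on the pairs $(j,i)$: the variable $a_{j,i,\alpha}$ has the basis vector $(j,i)$ as its multidegree, and $K[z]$ has multidegree $0$. Then $\overline F$ is homogeneous. Its multidegree $\phi$ is $1$ at the pairs $(k,i)$ and $0$ at the other pairs. Hence $T[z]/(\overline F)$ is the direct sum of its homogeneous components, and these are $K[z]$-modules.

All the $E_w$ have the same multidegree $\delta$. It is $1$ at the pairs $(k,i)$ with $i>p$ and $2$ at all other pairs. The squarefree monomials in the variables $a$ form a $K[z]$-basis of $T[z]$. Those of multidegree $\delta$ are exactly the $E_w$, and those of multidegree $\delta-\phi$ are exactly the $D_v$. By \eqref{column},
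$$\big(T[z]/(\overline F)\big)_\delta=\coker\big(\overline F:T[z]_{\delta-\phi}\to T[z]_\delta\big)\cong\coker L,$$
with $E_w$ corresponding to $e_w$. The composition
$$\coker L\xrightarrow{\ \iota\ }Q[z]/(F)\xrightarrow{\ \pi\ }T[z]/(\overline F)\longrightarrow\big(T[z]/(\overline F)\big)_\delta\cong\coker L$$
fixes every $e_w$, so it is the identity.

If the $\ell_{v,w}$ are linear forms, then $F$ and $\overline F$ are homogeneous of $z$-degree $1$, and all these maps preserve the $z$-degree.
\end{proof}

The proposition applies also to a matrix with at most $2^p$ rows and at most $2^p$ columns. We complete it with zeros, which only adds a free summand to its cokernel.

\begin{corollary}\label{weak}
The cokernel of a matrix with at most $2^p$ rows and columns, whose entries have degree at most $1$, is an $(8p^2+4p+1)$-quadratic summand.
\end{corollary}

\begin{proof}
The algebra $Q[z]/(F)$ is the quotient of $U[y,z]$ by the $2k^2=8p^2$ generators of $\fa$, the $2k=4p$ polynomials $q_{j,\alpha}$, and $F$.
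\end{proof}

Most of these equations serve only to define $T$, and they involve few variables. So we can shorten the system by applying the corollary to $T$ itself.

\begin{theorem}\label{strong}
Let $L$ be a matrix of linear forms with at most $2^p$ rows and columns, and put $p'=\lceil 4+2\log p\rceil$. Then $\coker L$, generated in degree $0$, is a graded $r$-quadratic summand with
$$r=4p+8p'^2+4p'+2 .$$
\end{theorem}

\begin{proof}
By Remark \ref{linear}, the $U$-module $T=U/\fa$ is the cokernel of a $(2k^2+1)\times 4k^2$ matrix with entries of degree at most $1$. We have $4k^2=16p^2\leq 2^{p'}$. By Corollary \ref{weak}, applied over the polynomial ring $U$, the module $T$ is an $(8p'^2+4p'+1)$-quadratic summand.

By Proposition \ref{split}, $\coker L$ is a graded direct summand of the quotient of $T[y,z]$ by the $4p+1$ polynomials $q_{j,\alpha}$ and $F$. They lie in $U[y,z]$, have degree at most $2$ and are homogeneous for the $z$-degree. Now apply Lemma \ref{subst}.
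\end{proof}

\section{The regularity of ideals generated by $n$ quadrics}

\begin{proof}[Proof of Theorem \ref{compress}]
Let $P=K[z_1,\dots,z_N]$ with $N\leq m$. We use a homogeneous form of Remark \ref{linear}. Let $C$ be the $P[h]$-module with generators $e_0,\dots,e_N$ of degree $0$ and the following relations:
\begin{enumerate}
\item $he_i-z_ie_0$, for $i=1,\dots,N$;
\item $\ell e_0$, for each linear generator $\ell$ of $I$;
\item $\sum_{i=1}^N\ell_ie_i$, for each quadratic generator of $I$, written as $\sum_{i=1}^N z_i\ell_i$ with linear forms $\ell_i\in P$.
\end{enumerate}
Give $e_0$ the $z$-degree $0$ and $e_1,\dots,e_N$ the $z$-degree $1$. Then $C$ is bigraded, and $C/(h-1)C\cong P/I$ as graded $P$-modules. By Lemma \ref{dehom} with $\varepsilon=1$,
$$t_i(C)\geq t_i(P/I)-1\qquad\text{for every } i .$$

From now on we keep only the standard grading of $P[h]$. The module $C$ is the cokernel of a matrix of linear forms with at most $2m$ rows and columns. We apply Theorem \ref{strong} over the polynomial ring $P[h]$, with $p=\lceil\log 2m\rceil$. It shows that $C$ is a graded $r$-quadratic summand with
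$$r=4p+O((\log p)^2)\leq 4\log m+\gamma_0(\log\log m)^2,$$
for an absolute constant $\gamma_0$. Proposition \ref{transfer} gives an ideal $J$ generated by at most $r$ quadrics with $t_i(S/J)\geq t_i(C)$ for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the lower bound. For large $n$ put
$$s=\lfloor n/4-\gamma_0(\log n)^2\rfloor,\qquad m=2^s,\qquad r=2^{s-5}.$$
Then $22r\leq m$, so Theorem \ref{compress} applies to the ideal $I_r$ of Theorem \ref{koh}. It gives an ideal $J\subset S$ generated by at most $4s+\gamma_0(\log s)^2\leq n$ quadrics, such that
$$\reg S/J\ \geq\ t_2(S/J)-2\ \geq\ 2^{2^{r-1}}-3\ \geq\ 2^{2^{2^{s-6}}}.$$
This proves the lower bound, for $\reg$ and for $t_2$, with $\gamma=\gamma_0+1$.

The upper bound is a combination of known results. Graded Betti numbers do not change under field extension, so we may assume that $K$ is algebraically closed. Let $I\subset S$ be generated by at most $n$ quadrics. By \cite[Theorem 1.11]{AH3} these quadrics lie in a subalgebra $A=K[G_1,\dots,G_N]$, where $G_1,\dots,G_N$ is a regular sequence of linear and quadratic forms and
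$$N\leq 2^{n+1}(n-2)+4\leq n\,2^{n+1}.$$
Let $I_0$ be the ideal they generate in $A$. Embed $A$ in the standard graded polynomial ring $S'=K[X_1,\dots,X_N]$ by $G_i\mapsto X_i^{\deg G_i}$. Both $S$ and $S'$ are graded free $A$-modules. So $S/I$, $A/I_0$ and $S'/I_0S'$ have the same graded Betti numbers.

The ideal $I_0S'$ is generated by quadrics in $N$ variables, and we may assume $N\geq2$. By \cite{CS} its regularity is at most $4^{2^{N-2}}$. Hence $\reg S/I\leq 2^{2^N}$, and the upper bound follows from $\log N\leq n+\log n+1$.
\end{proof}

Our first corollary concerns Gr\"obner bases.

\begin{corollary}
Over every field there are ideals generated by at most $n$ quadrics all of whose Gr\"obner bases, in every system of linear coordinates and for every monomial order, contain an element of degree at least
$$2^{2^{2^{n/4-O((\log n)^2)}}}.$$
\end{corollary}

\begin{proof}
Let $J\subset S$ be the ideal constructed above, and suppose that an initial ideal $J'$ of $J$ is generated in degrees at most $D$. The Taylor resolution gives $t_2(S/J')\leq 2D$. By semicontinuity of graded Betti numbers, $t_2(S/J)\leq t_2(S/J')$. So $D\geq t_2(S/J)/2$.
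\end{proof}

The second one is the version for sheaves.

\begin{corollary}
The largest regularity of the ideal sheaf of a subscheme cut out by $n$ quadrics, in a projective space of arbitrary dimension over $K$, is $2^{2^{2^{\Theta(n)}}}$.
\end{corollary}

\begin{proof}
The regularity of an ideal bounds that of its sheaf from above, and the two agree for a nonzero proper saturated ideal. If we add one variable to $S$, the ideal $J$ becomes saturated and its Betti numbers do not change. So both bounds follow from Theorem \ref{main}.
\end{proof}

\begin{remark}
By the bound of \cite{CS}, ideals of quadrics with triply exponential regularity must involve exponentially many variables. Theorem \ref{main} determines the number of exponentials in $R_K(n)$, but not the constant in the top exponent. We do not know whether $(\log\log\log R_K(n))/n$ has a limit. All its limit points lie between $1/4$ and $1$.
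\end{remark}

\end{document}
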